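# The cavity method on the Nishimori line: from the replica symmetric solution to a sampler

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

The cavity method describes a spin glass on a random graph by removing one spin and treating its former neighbors as independent. Its equations can be run on a single sample, and this suggests a way of drawing configurations: fix the spins one at a time, each according to an estimate of its conditional marginal. The review of Braunstein and Semerjian [1] closes with this ancestral sampling scheme, which is fair when the marginals are exact. Its Belief Propagation (BP) version was analyzed heuristically in [2], and rigorously in a few cases [3, 4]. The obstacle to a proof is precision. Rigorous cavity arguments usually give marginals up to an error $o(1)$, while a sampler accumulates $N$ errors and needs their squares to be roughly of order $1/N$.

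Sampling on sparse random graphs has advanced quickly. Glauber dynamics mixes rapidly for diluted spin glasses at high enough temperature [5, 6]. Polynomial-time samplers now reach the reconstruction threshold, exactly or to leading order, for colorings [7], $k$-SAT [8, 9] and spin systems on random regular graphs [10]. A sampler built on BP is analyzed in [11] for the Potts antiferromagnet. All these results lie in the non-reconstruction regime. Beyond it, He, Li and Yang [12] count the solutions of random $k$-SAT but do not sample them. The closest result to ours is due to Li [13], who samples the posterior of the *fully connected* Gaussian $\mathbb Z_2$ synchronization model throughout its ordered phase, also with a sequentially generated proposal.

We treat here the finite-connectivity model, in which the fields are not Gaussian and the order parameter is a distribution. We show that **the diluted spin glass on the Nishimori line can be sampled in polynomial time, with vanishing total variation error, at every point except the critical one**. Its partition function can also be computed up to a factor $1+o(1)$. This covers the whole ordered phase, where reconstruction is possible and where, to our knowledge, no such sampler was known. The main step is a cavity recursion that attains mean square error $O(1/N)$ on average along the decimation.

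Section 2 contains the analytic part: the model and the main theorem (Sec. 2.1), the propagation of errors through the cavity equation (Sec. 2.2), and the strict stability of its solution (Sec. 2.3). Section 3 builds rough marginals (Sec. 3.1), precise ones (Sec. 3.2), and finally the sampler (Sec. 3.3).

## 2. The cavity method for the planted spin glass

### 2.1 Models on random graphs

Fix $d>0$ and a symmetric probability law $\pi$ on $[-\rho,\rho]$, with $\rho<1$. Draw $\sigma^*$ uniformly in $\{\pm1\}^N$. Each pair $\{i,j\}$ receives a Poisson$(d/N)$ number of edges, and each edge $e=\{i,j\}$ receives an independent coupling $t_e$ of law $(1+t\sigma_i^*\sigma_j^*)\pi(\mathrm dt)$. Let $G$ be the graph with its couplings. The law of $\sigma^*$ given $G$ is

$$
\mu(\sigma)=\frac1Z\prod_{e=\{i,j\}}(1+t_e\sigma_i\sigma_j).
$$

With $t_e=\tanh\beta J_e$, this is the Gibbs measure of a diluted spin glass on its Nishimori line, presented in a hidden gauge. When $\pi$ is uniform on $\{\pm\rho\}$ it is the posterior of the censored block model. The *gauge variables* $t_e\sigma_i^*\sigma_j^*$ are i.i.d., and independent of the graph and of $\sigma^*$. The phase is decided by

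$$
\lambda=d\int t^2\,\pi(\mathrm dt),
$$

the reconstruction (Kesten–Stigum) threshold being $\lambda=1$.

**Theorem 1.** *Let $\lambda\neq1$. There is a randomized algorithm, running in time $N^{C}$, which on input $G$ returns a configuration $\hat\sigma$ and a number $\hat Z$ such that*

$$
\mathbb E\,\big\|\mathrm{Law}(\hat\sigma\mid G)-\mu\big\|_{\rm TV}\le\frac{C}{\log N},
\qquad
\mathbb E\min\Big\{1,\Big|\frac{\hat Z}{Z}-1\Big|\Big\}\le\frac{C}{\log N}.
$$

Throughout, $N$ is large. Constants, including those used by the algorithm, depend only on $d$ and $\pi$ unless stated otherwise. Real arithmetic, elementary functions and random draws have unit cost.

The theorem also holds on $G(N,d/N)$. Indeed, forbidding multiple edges is an event of probability bounded below, and it produces $G(N,d/(N+d))$, which is within $O(N^{-1/2})$ of $G(N,d/N)$ in total variation. For $\lambda<1$ it holds, with error $o(1)$, for the unplanted Viana–Bray model with i.i.d. couplings of law $\pi$. The planted law has density $2^{-N}Z$ with respect to that model, and $\log(2^{-N}Z)$ is tight there [14].

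We write $\mathbb P_{n,\theta}$ for the same model on $n\le N$ vertices, still with edge intensity $d/N$, in which each spin $\sigma_u^*$ is *revealed* independently with probability $\theta$. An instance $H$ consists of the graph, the couplings and the revealed spins, and $m_u(H)=\mathbb E[\sigma_u^*\mid H]$. The relative entropy between two $\pm1$ variables of means $y$ and $x$ is

$$
\mathrm{kl}(y,x)=\int_x^y\frac{y-z}{1-z^2}\,\mathrm dz\ \ge\ \tfrac12(y-x)^2 .
$$

### 2.2 The replica symmetric cavity equation

Let $\Lambda$ be a law of pairs $(y,x)\in[-1,1]^2$, where $y$ stands for an exact cavity magnetization and $x$ for an estimate of it. The *star model* consists of a uniform spin $s$, a degree $k\sim$ Poisson$(d)$, i.i.d. pairs $(y_i,x_i)\sim\Lambda$, and couplings $t_i$ of law $(1+tsy_i)\pi(\mathrm dt)$. The cavity equation gives

$$
Y=\tanh\sum_{i=1}^k\operatorname{atanh}(t_iy_i),\qquad
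X=\tanh\sum_{i=1}^k\operatorname{atanh}(t_ix_i).\tag{1}
$$

Here $Y$ is the conditional mean of $s$ given the other variables. Given $s$, the triples $(y_i,x_i,t_i)$ form a Poisson process. We shall use Mecke's formula: a sum over the points of such a process can be averaged by adding one point, drawn from the intensity, to an independent copy of the process.

When $y$ has law $\nu$, let $a$ be a variable distributed as $Y$. It is symmetric, and the pair $(s,Y)$ has density $1+sY$ with respect to the product of its marginals. Define

$$
M_\nu(z)=\mathbb E\,\frac{1-a^2}{1+az}=\mathbb E\,\frac{1-a^2}{1-a^2z^2}\le1,
\qquad
\chi_\nu(y)=d\int\frac{t^2M_\nu(ty)}{1-t^2y^2}\,\pi(\mathrm dt),
$$

$$
B_\nu(y,x)=\int_x^y(y-z)\chi_\nu(z)\,\mathrm dz,
\qquad
\Gamma(\nu)=\sup_{|y|\le1}(1-y^2)\chi_\nu(y).
$$

Then $B_\nu\le\Gamma(\nu)\,\mathrm{kl}$, $\ \Gamma(\nu)\le\lambda$, and $\chi_\nu\le\lambda/(1-\rho^2)$.

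The function $\Gamma$ depends only on the law of $|y|$, and is Lipschitz in that law for the Wasserstein distance $W_1$. To see this, note that for $|z|\le\rho$ the quantity $M_\nu(z)$ is the mean, given $s=1$, of a bounded Lipschitz function of $\operatorname{atanh}Y$. Its derivative along the segment from $\nu$ to $\nu'$ is, by Mecke's formula, the integral of an even Lipschitz function of $y$ against $\nu'-\nu$.

**Lemma 2.** *Let $\nu$ be the law of $y$, let $\Delta=\mathbb E(y-x)^2$, and let $S=\operatorname{atanh}X-\operatorname{atanh}Y$.*

*(a) For every $\Lambda$,*

$$
\mathbb E\,\mathrm{kl}(Y,X)\le\mathbb E B_\nu(y,x)+C\Delta^{3/2},
\qquad
\mathbb E\big[S^2e^{2|S|}\big]\le C\Delta .
$$

*(b) If $\mathbb E[y\mid x]=x$ and $x$ has law $\nu'$, then $\mathbb E\,\mathrm{kl}(Y,X)\le\Gamma(\nu')\,\mathbb E\,\mathrm{kl}(y,x)$.*

*Proof.* Put $f_a(z)=(z+a)/(1+az)$. The function

$$
y\mapsto(1+aty)\,\mathrm{kl}\big(f_a(ty),f_a(tx)\big)
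$$

vanishes at $y=x$ together with its derivative. Its second derivative is $t^2(1-a^2)/[(1+aty)(1-t^2y^2)]$. Averaging over independent $a$ and $t\sim\pi$ gives the cost of a single wrong message:

$$
d\,\mathbb E\big[(1+aty)\,\mathrm{kl}(f_a(ty),f_a(tx))\big]=B_\nu(y,x).\tag{2}
$$

(b) In this case $X$ is the conditional mean of $s$ given $\mathcal F=(k,(x_i,t_i)_i)$. The $y_i$ are independent given $s$ and $\mathcal F$, so

$$
\mathbb E\,\mathrm{kl}(Y,X)=I(s;y_1,\dots,y_k\mid\mathcal F)\le\mathbb E\sum_i I(s;y_i\mid\mathcal F).
$$

By Mecke's formula and (2), the right side equals $\mathbb E B_{\nu'}(y,x)$.

(a) Write $h_i=\operatorname{atanh}(t_iy_i)$, $h=\sum_ih_i$ and $\gamma_i=\operatorname{atanh}(t_ix_i)-h_i$. Then $S=\sum_i\gamma_i$ and $|\gamma_i|\le C|x_i-y_i|$. The second inequality follows because $k$ has all exponential moments and is independent of the pairs.

We have $\mathrm{kl}(Y,X)=\Psi(S)$, where $\Psi(z)=\log\cosh(h+z)-\log\cosh h-z\tanh h$. The function $\phi(z)=\Psi(z)-\frac12z^2\operatorname{sech}^2h$ satisfies $\phi(0)=0$ and $|\phi''(z)|\le|z|$. Hence

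$$
|\phi(z+z')-\phi(z)-\phi(z')|\le\tfrac12|zz'|\,(|z|+|z'|).
$$

Adding the $\gamma_i$ one at a time gives

$$
\Psi(S)\le\sum_i\Psi(\gamma_i)+\operatorname{sech}^2h\sum_{i<j}\gamma_i\gamma_j+k\sum_{i\ne j}\gamma_i^2|\gamma_j| .
$$

The first sum has mean $\mathbb E B_\nu(y,x)$, by (2). The last has mean at most $C\Delta^{3/2}$. It remains to show that the middle term has nonpositive mean.

Let $(\eta,\gamma)$ and $(\eta',\gamma')$ be independent copies of the pair $(h_1,\gamma_1)$, computed with $t\sim\pi$. Let $\alpha=\operatorname{atanh}a$ be independent of both. Averaging over $s$ gives

$$
\mathbb E_s(1+s\tanh\alpha)(1+s\tanh\eta)(1+s\tanh\eta')=\frac{\cosh(\alpha+\eta+\eta')}{\cosh\alpha\cosh\eta\cosh\eta'}.
$$

Two applications of Mecke's formula, and the identity $\operatorname{sech}z=\frac12\int e^{i\omega z}\operatorname{sech}(\pi\omega/2)\,\mathrm d\omega$, then express the mean of the middle term as

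$$
\frac{d^2}{4}\int\mathbb E\big[e^{i\omega\alpha}\operatorname{sech}\alpha\big]\,
\Big(\mathbb E\big[\gamma\,e^{i\omega\eta}\operatorname{sech}\eta\big]\Big)^2
\operatorname{sech}\frac{\pi\omega}{2}\,\mathrm d\omega .
$$

Changing $t$ to $-t$ reverses both $\eta$ and $\gamma$. The squared expectation is therefore the square of an imaginary number. On the other hand, $1+\tanh\alpha=e^\alpha\operatorname{sech}\alpha$, and $h$ is compound Poisson given $s=1$, so

$$
\mathbb E\big[e^{i\omega\alpha}\operatorname{sech}\alpha\big]
=\mathbb E\big[e^{(i\omega-1)h}\mid s=1\big]
=\exp\Big(d\,\mathbb E[\cos(\omega\eta)\operatorname{sech}\eta]-d\Big)>0 .
$$

The integral is thus nonpositive. ∎

Part (a) makes no assumption on the origin of the errors. This matters on a finite graph, where the estimates are not conditional expectations.

### 2.3 Stability of the replica symmetric solution

Consider a Galton–Watson tree with Poisson$(d)$ offspring and a uniform root spin. The edge above a vertex $u$ carries an independent coupling $t_u\sim\pi$, and $\sigma_u$ has conditional mean $t_u$ times the spin of its parent. Each spin at depth less than $\ell$ is revealed with probability $\theta$.

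Let $c_\ell$ be the conditional mean of the root spin when the spins at depth $\ell$ are also known. Let $b_\ell$ be this mean when they are replaced by signs $\tau_u$, with $\sigma_u\tau_u$ i.i.d. of mean $s_0$. Thus $b_\ell$ is computed by iterating (1) from the leaf values $s_0\tau_u$, a revealed vertex sending its own spin. Let $\nu_\ell$ be the law of $b_\ell$.

Mossel, Neeman and Sly [15] proved that the leaf noise is forgotten when $\lambda$ is large. A one-step contraction was found in [16] for part of the parameter range, and Yu and Polyanskiy [17] proved uniqueness of the nontrivial fixed point throughout. We need the following uniform contraction. Its proof uses the electrical estimator of Evans, Kenyon, Peres and Schulman [18].

**Proposition 3.** *Suppose that $\lambda>1$ and $0<s_0<1$, or that $\lambda<1$ and $s_0=0$. There are $\Gamma_0\in(0,1)$ and $\ell_0$, depending also on $s_0$, such that for all $\theta\in[0,1]$ and $\ell\ge\ell_0$,*

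$$
\Gamma(\nu_\ell)\le\Gamma_0,\qquad\mathbb E(c_\ell-b_\ell)^2\le2\,\Gamma_0^{\ell-\ell_0}.
$$

*Proof.* The second bound follows from the first by Lemma 2(b). Indeed $\mathbb E[c_\ell\mid b_\ell]=b_\ell$, a revealed root contributes no error, and $\mathbb E\,\mathrm{kl}(c_{\ell_0},b_{\ell_0})\le\log2$. For $\lambda<1$ the first bound follows from $\Gamma\le\lambda$. Assume now that $\lambda>1$.

Let $T_u$ be the product of the couplings from the root to $u$. Give the edge above $u$ the resistance $(1-t_u^2)/T_u^2$, and let $\mathcal C$ be the conductance from the root to infinity. The series and parallel laws give

$$
\mathcal C\overset{\rm d}=\sum_{i=1}^k\frac{t_i^2\,\mathcal C_i}{1+(1-t_i^2)\,\mathcal C_i},\tag{3}
$$

where $k\sim$ Poisson$(d)$, the $t_i$ have law $\pi$, and the $\mathcal C_i$ are copies of $\mathcal C$, all independent.

We have $\mathbb P(\mathcal C>0)>0$. The martingale $\lambda^{-n}\sum_{|u|=n}T_u^2$ is bounded in $L^2$, because $d\int t^4\,\mathrm d\pi<\lambda^2$. Call its limit $W$, and call $W_u$ the corresponding limit for the subtree of $u$. The flow $\lambda^{-|u|}T_u^2W_u$ has strength $W$, and its expected energy is at most $\sum_n\lambda^{-n}\mathbb EW^2<\infty$.

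When $\mathcal C>0$, let $\varphi$ be the unit current flow. Given the tree, the couplings and the root spin, the statistic $\sum_{|u|=\ell}\varphi_u\tau_u/(s_0T_u)$ has mean equal to the root spin. Summing martingale increments, its variance is

$$
R_\ell=\sum_{0<|u|\le\ell}\varphi_u^2\,\frac{1-t_u^2}{T_u^2}+(s_0^{-2}-1)\sum_{|u|=\ell}\frac{\varphi_u^2}{T_u^2}.
$$

The first sum tends to $1/\mathcal C$. The second is at most a constant times the energy at level $\ell$, and so tends to zero.

Now $(1-z^2)M_{\nu_{\ell-1}}(z)$ is the minimum mean square error on an unrevealed root spin of prior mean $z$. The best affine function of our statistic has error $(1-z^2)/[1+(1-z^2)/R_\ell]$. Hence

$$
M_{\nu_\ell}(z)\le\mathbb E\,\frac1{1+(1-z^2)\,\mathcal C}+o(1)
$$

as $\ell\to\infty$, uniformly in $z$ and $\theta$. Put $w=1-y^2$ and $w_t=1-t^2y^2=1-t^2+t^2w$. It now suffices to prove that

$$
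g(w)=d\int t^2\,\frac{w}{w_t}\,\mathbb E\Big[\frac1{1+w_t\,\mathcal C}\Big]\pi(\mathrm dt)<1\qquad(0\le w\le1),
$$

since $g$ is continuous on this compact interval.

Clearly $g(0)=0$. For $w>0$, Mecke's formula applied to (3) gives, with $\mathcal C'$ an independent copy of $\mathcal C$,

$$
\mathbb E\,\frac{\mathcal C}{1+w\mathcal C}
=d\,\mathbb E\,\frac{t^2\,\mathcal C'}{1+w\,\mathcal C+w_t\,\mathcal C'+w(1-t^2)\,\mathcal C\mathcal C'} .
$$

We have $w\le w_t$ and $1-t^2\le w_t$. Comparing coefficients, the last denominator is at most

$$
\frac{w_t}{w}\,(1+w_t\,\mathcal C)(1+w\,\mathcal C'),
$$

with strict inequality when $t\neq0$ and $\mathcal C\mathcal C'>0$. Therefore

$$
\mathbb E\,\frac{\mathcal C}{1+w\mathcal C}>g(w)\;\mathbb E\,\frac{\mathcal C'}{1+w\mathcal C'},
$$

which says that $g(w)<1$. ∎

## 3. Algorithmic outcomes

In this section $\theta\ge\theta_0=A_0\log N/N$, for a large constant $A_0$, and all bounds are uniform in such $\theta$. Every call to a procedure uses fresh randomness. Arbitrary choices, such as orders and vertex names, are made uniformly at random.

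### 3.1 Reference values for the marginals

We use two published results.

* **Weak recovery** [19, the proposition on the labeled symmetric block model]. Consider our model on the simple graph $G(n,d/n)$, with $\lambda>1$. A polynomial-time spectral algorithm returns $\tau\in\{\pm1\}^n$ with $|n^{-1}\sum_u\sigma_u^*\tau_u|\ge s_1$, with probability at least $p_0$, for some constants $s_1,p_0>0$. (The parameter $\beta$ of [19] equals $\lambda$ here.) After a random gauge transformation of the input, this holds for each value of $\sigma^*$.
* **Reverse hypercontractivity** [20, Corollary 1.11]. On a product of probability spaces, let $T$ resample each coordinate independently with probability $\delta$. Then $\|Tf\|_q\ge\|f\|_p$ for $f\ge0$, whenever $q<p<1$ and $1-\delta\le(1-p)/(1-q)$. The case of finite spaces implies the general one for bounded $f$, by conditioning on finite partitions.

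**Lemma 4.** *Let $\lambda>1$. There is $s_0\in(0,1)$ such that, from $H\sim\mathbb P_{n,\theta}$ with $n\ge N-2\sqrt N$, one can compute in polynomial time numbers $g_u\in[-1,1]$ satisfying*

$$
\Big|\frac1n\sum_u\sigma_u^*g_u-s_0\Big|\le N^{-1/3}
$$

*with probability $1-O(N^{-3})$.*

For $\lambda<1$ we simply take $s_0=0$ and $g=0$.

*Proof.* Choose $\delta>0$ with $(1-2\delta)(1-\delta)^2\lambda>1$, and put $d'=(1-2\delta)d$. Set each edge aside with probability $\delta$. Among the others, keep those that are alone on their pair, and thin them so that each pair carries an edge with probability exactly $d'/n$. Call the result $G_1$.

A *trial* modifies $G_1$ by replacing each pair, with probability $\delta$, by a blank one. A blank pair has an edge with probability $d'/n$, and a coupling drawn from $\pi$. After multiplying all couplings by $1-\delta$, we obtain an instance of our model above its threshold. The trial ends by running the weak recovery algorithm on it.

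Fix $\sigma^*$. The law of a blank pair is the equal mixture of its planted law and of the planted law with $\sigma_i^*\sigma_j^*$ reversed. The modification can therefore be performed in two stages:

1. Resample each pair from its planted law with probability $\delta'=\delta/(2-\delta)$.
2. Resample each pair from the reversed law with probability $\delta/2$.

The conditional success probability of a trial is thus $Tf(G_1)$, where $T$ is the first stage, $0\le f\le1$ and $\mathbb Ef\ge p_0$. Reverse hypercontractivity with $p=-q=\delta'/2$ gives $\mathbb E(Tf)^{-\delta'/2}\le1/p_0$. Hence $Tf\ge N^{-6/\delta'}$ with probability $1-O(N^{-3})$. With the same probability, at least one of $\lceil N^{1+6/\delta'}\rceil$ trials succeeds.

Let $\tau$ be a candidate, with overlap $o=n^{-1}\sum_u\sigma_u^*\tau_u$. The sum of $t_e\tau_i\tau_j$ over the edges set aside is compound Poisson, with mean $\delta\lambda(n^2o^2-n)/(2N)$. By Bernstein's inequality it deviates by more than $N^{0.6}$ with probability at most $e^{-cN^{0.2}}$. We thus learn every $o^2$ to within $O(N^{-0.4})$. Keep the best candidate, and let $\hat o\ge s_1-o(1)$ be the estimate of its $|o|$.

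The revealed set is independent of all this. The sum of $\sigma_u^*\tau_u$ over revealed vertices therefore has the sign of $o$, except with probability $e^{-c\theta n}\le N^{-3}$ when $A_0$ is large. Orient $\tau$ accordingly and return $g=s_0\tau/\hat o$, with $s_0=s_1/2$, truncating to $[-1,1]$ if necessary. ∎

We now boost this guess by local BP, following the idea of [15]. Put

$$
L=\lfloor\log^2N\rfloor,\qquad\ell=\Big\lfloor\frac{\log N}{20\log(d+2)}\Big\rfloor .
$$

Given $H$ and vertices $u_1,\dots,u_L$, the *reference procedure* is as follows.

1. Explore $H$ breadth first from these vertices simultaneously, to depth $\ell$. Return zeros if more than $\sqrt N$ vertices are found.
2. Delete the vertices of depth less than $\ell$, and apply Lemma 4 to the remaining instance $H^*$.
3. Give each vertex $u$ of depth $\ell$ the value $s_0\tau_u$, where $\tau_u$ is a random sign of mean $g_u$.
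4. Propagate by (1) along the exploration forest, a revealed vertex sending its spin. Return the values $b^1,\dots,b^L$ at the roots.

Let $\nu_H$ be the empirical law of the $m_u(H)$, padded with zeros to $N$ entries, and put $\Gamma_1=(1+\Gamma_0)/2$.

**Lemma 5.** *Let $H\sim\mathbb P_{n,\theta}$ with $n\ge N-\sqrt N$, and let the $u_i$ be independent and uniform. For every $\varepsilon\in(0,1)$ there is an integer $k(\varepsilon)$ such that, with probability $1-O_\varepsilon(N^{-2})$, fewer than $k(\varepsilon)$ indices satisfy $|b^i-m_{u_i}(H)|>\varepsilon$. Moreover, $\Gamma(\nu_H)\le\Gamma_1$ with probability $1-O(N^{-2})$.*

*Proof.* We work with gauge variables. Take $L$ independent trees of depth $\ell$ as in Sec. 2.3. The $j$-th moment of the size of each is at most $C_j(d+2)^{j\ell}\le C_jN^{j/20}$. Their total size is therefore at most $N^{1/10}$, except with probability $O(N^{-3})$.

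Label the roots by the $u_i$, and the other nodes by independent uniform elements of $\{1,\dots,N\}$. We generate the exploration of $H$ from this forest. When a vertex is processed, its edges to unprocessed vertices are given by the children of its node that carry such labels. Poisson thinning shows that this has the correct law.

Call a node *defective* if its label is not a vertex of $H$ or has already been used. Given the past, this has probability $O(N^{-1/2})$.

The vertex set of $H^*$ is determined before the leaf labels are drawn. Its spins, internal edges and revealed set have not been examined, so Lemma 4 applies to it. Given $H^*$, $\sigma^*$ and a successful $g$, the product $\sigma_u^*\tau_u$ at a uniform leaf label has mean $s_0+O(N^{-1/3})$. We can couple it to the corresponding product in the tree with failure probability $O(N^{-1/3})$, and we call a failure a defect as well.

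Fifteen or more defects occur with probability $O((N^{1/10-1/3})^{15})=O(N^{-3})$. A defect affects at most two trees: its own, and the one that first used its label.

Let $c^i$ be the conditional mean of $\sigma^*_{u_i}$ given $H$ and all spins at distance at least $\ell$ from $u_i$. In an unaffected tree, every edge incident to a vertex of depth less than $\ell$ is a tree edge. Hence $(c^i,b^i)$ equals the pair $(c_\ell,b_\ell)$ of that tree, up to a common sign.

By Proposition 3, each tree has $|c_\ell-b_\ell|>\varepsilon/2$ with probability $O_\varepsilon(N^{-c})$, for some $c>0$. The trees are independent. So there is a constant $k_0$ such that

$$
\mathbb P\big(\#\{i:|c^i-b^i|>\varepsilon/2\}>k_0\big)=O_\varepsilon(N^{-3}).\tag{4}
$$

Now condition on $H$, the $u_i$ and the coins of the procedure. Then $b^i$ is fixed and $c^i$ has mean $m_{u_i}$. If $|b^i-m_{u_i}|>\varepsilon$, the conditional probability that $|c^i-b^i|>\varepsilon/2$ is at least $\varepsilon/4$.

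Suppose that this happens for at least $k(\varepsilon)=\lceil4(k_0+1)/\varepsilon\rceil$ indices. The count in (4) then has conditional mean at least $k_0+1$, so it exceeds $k_0$ with conditional probability at least $1/L$. By (4), the supposition has probability $O_\varepsilon(LN^{-3})$. This proves the first claim.

Finally, the $|m_{u_i}|$ are an i.i.d. sample from the magnetizations of $H$. All but $k(\varepsilon)+30$ of them are within $\varepsilon$ of an i.i.d. sample of $|b_\ell|$. Apply the Dvoretzky–Kiefer–Wolfowitz inequality to both samples. With probability $1-O_\varepsilon(N^{-2})$, the laws of $|y|$ under $\nu_H$ and $\nu_\ell$ are then within $4\varepsilon$ in $W_1$. The second claim follows for small $\varepsilon$, since $\Gamma$ is Lipschitz. ∎

We write $b(H,u)$ for the first output of the reference procedure when $u_1=u$ and the other roots are uniform.

### 3.2 Marginals with error of order $1/N$

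We now apply the cavity prescription literally, deleting each vertex before querying its neighbors, as in a self-avoiding-walk recursion [21]. Lemma 2(a) gives a contraction only for small errors, so each answer is submitted to a test. A projection plays a related role in [12].

Fix a small constant $\varepsilon$, chosen below, and put $k_*=k(\varepsilon)$ and $p=\lceil12k_*/\varepsilon^2\rceil$. Two procedures call each other.

* **Cavity step $X_r(H,v)$.** If $v$ is revealed, return its spin. Otherwise return $0$ if $r=0$, and for $r>0$ return
$$
\tanh\sum_{e=\{v,u\}}\operatorname{atanh}\big(t_e\,\widetilde X_{r-1}(H-v,u)\big).
$$
* **Tested value $\widetilde X_r(H,u)$.** Draw uniform vertices $u_1,\dots,u_L$ and compute their reference values $b^i$. Compute $x^i=X_r(H,u_i)$ for $i\le p$. If $|x^i-b^i|>2\varepsilon$ for at least $2k_*$ of these indices, *reject* and return a fresh $b(H,u)$. Otherwise return a fresh $X_r(H,u)$.

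For $H\sim\mathbb P_{n,\theta}$, define

$$
K_r(n,\theta)=\mathbb E\big[\mathrm{kl}(m_v(H),X_r(H,v))\ \big|\ v\text{ is not revealed}\big].
$$

**Theorem 6.** *Let $\lambda\ne1$. For a suitable $\varepsilon$ and some $r=O(\log N)$,*

$$
\int_{\theta_0}^1K_r(N,\theta)\,\mathrm d\theta\le\frac CN .
$$

*The running time of $X_r$ is bounded, whatever spins are revealed, by a random variable of mean $N^{O(1)}$.*

*Proof.* It is convenient to use the truncated divergence

$$
D(y,x)=\int_x^y(y-z)\min\Big\{\frac1{1-z^2},\ 1+\frac{2\lambda}{1-\rho^2}\Big\}\mathrm dz .
$$

It satisfies $\frac12(y-x)^2\le D\le\min\{\mathrm{kl},\,C(y-x)^2\}$. Since $\Gamma_1\ge1/2$, we also have

$$
B_\nu\le\Gamma_1D\quad\text{whenever }\Gamma(\nu)\le\Gamma_1.\tag{5}
$$

For an estimator $z(H,u)$, let $\Delta[z]$ and $\mathcal D[z]$ be the means of $(z-m_u)^2$ and $D(m_u,z)$. These means are conditional on $H$, with $u$ uniform.

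**Effect of the test.** Let $\beta(H)$ be the conditional probability that at least $k_*$ reference values are wrong by more than $\varepsilon$. By Lemma 5, $\mathbb E\beta=O(N^{-2})$. Call $H$ *good* if

$$
\Gamma(\nu_H)\le\Gamma_1,\qquad\beta(H)\le\varepsilon^2,\qquad\Delta[b]\le\zeta,
$$

where $\zeta\le\varepsilon^2$ is a constant chosen after $p$.

The roots of the reference procedure are exchangeable. For any $\varepsilon'$, therefore, $\Delta[b]\le\varepsilon'^2+4k(\varepsilon')/L+4\beta'(H)$, where $\beta'$ is defined like $\beta$ with $\varepsilon'$ in place of $\varepsilon$. Taking $\varepsilon'^2=\zeta/3$ and using Markov's inequality, we find that $H$ is good with probability $1-O(N^{-2})$.

Given $H$, the value $\widetilde X_r$ is a mixture of $b$ and $X_r$, with weights $q$ and $1-q$, where $q$ is the rejection probability. Let $\varpi$ be the conditional probability that $X_r$ is wrong by more than $3\varepsilon$.

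Suppose that fewer than $k_*$ reference values are wrong by more than $\varepsilon$. Then rejection requires some $x^i$ to be wrong by more than $\varepsilon$. Acceptance requires fewer than $3k_*$ of the $x^i$ to be wrong by more than $3\varepsilon$. Consequently

$$
q\le\beta+\frac{p}{\varepsilon^2}\Delta[X_r],
\qquad
(1-q)\varpi\le\beta+\varpi\,\mathbb P(\mathrm{Bin}(p,\varpi)<3k_*)\le\beta+\frac{3k_*}p .
$$

The last step uses $\varpi\,\mathbb P(\mathrm{Bin}(p,\varpi)=j)=\frac{j+1}{p+1}\mathbb P(\mathrm{Bin}(p+1,\varpi)=j+1)$.

We also have $\Delta[X_r]\le9\varepsilon^2+4\varpi$ and $\mathcal D[\widetilde X_r]\le\mathcal D[X_r]+Cq\Delta[b]$. For $\zeta$ small enough, every good $H$ thus satisfies

$$
\Delta[\widetilde X_r]\le15\varepsilon^2,
\qquad
\mathcal D[\widetilde X_r]\le(1+\varepsilon)\mathcal D[X_r]+C\beta(H).\tag{6}
$$

**One cavity step.** Let $v$ be unrevealed, and put $H'=H-v$, which has law $\mathbb P_{n-1,\theta}$. Given $H'$, the spin $s=\sigma_v^*$ is uniform. The degree $k$ of $v$ is Poisson$(d(n-1)/N)$, and its neighbors $u_1,\dots,u_k$ are independent and uniform. Their spins follow the posterior of $H'$, and the couplings have laws $(1+ts\sigma_{u_i}^*)\pi(\mathrm dt)$. Put $y_i=m_{u_i}(H')$ and $x_i=\widetilde X_{r-1}(H',u_i)$. Call $P$ the joint law of all these variables, including $H'$.

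Let $P_0$ be the law obtained by replacing the $k$ neighboring spins with independent spins of means $y_i$. Under $P_0$ and given $H'$, we have exactly the star model, with $\nu=\nu_{H'}$. The padding by pairs $(0,0)$ accounts for the slightly smaller mean degree. By the chain rule, the relative entropy $\mathrm{KL}(P\|P_0)$ is

$$
J_{n-1}(\theta)=\mathbb E\sum_{i=2}^kI\big(\sigma^*_{u_i};\sigma^*_{u_1},\dots,\sigma^*_{u_{i-1}}\mid H',u_1,\dots,u_i\big).
$$

With $Y$ and $X$ given by (1), put $f=\log[(1+sY)/(1+sX)]$. Then

$$
K_r(n,\theta)=\mathbb E_P\log\frac{1+s\,m_v(H)}{1+sY}+\mathbb E_Pf .
$$

The first term is the relative entropy between the conditional laws of $s$ given the observed variables, under $P$ and under $P_0$. It is therefore at most $J_{n-1}$.

For the second term, the entropy inequality $\varepsilon\mathbb E_Pf\le J_{n-1}+\log\mathbb E_{P_0}e^{\varepsilon f}$ yields

$$
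\mathbb E_Pf\le\frac{J_{n-1}}\varepsilon+\mathbb E_{P_0}\mathrm{kl}(Y,X)+\varepsilon\,\mathbb E_{P_0}\big[f^2e^{|f|}\big].
$$

Since $|f|\le2|S|$, Lemma 2(a) controls the last two terms. Given any $H'$, their sum is bounded by a constant. Given a good $H'$, (5) and (6) bound it by

$$
(\Gamma_1+C_1\varepsilon)\,\mathcal D[\widetilde X_{r-1}]
\le(\Gamma_1+C_1\varepsilon)(1+\varepsilon)\,\mathcal D[X_{r-1}]+C\beta(H'),
$$

where $C_1$ does not depend on $\varepsilon$. Choose $\varepsilon$ so that $\kappa=(\Gamma_1+C_1\varepsilon)(1+\varepsilon)<1$. As $\mathbb E\,\mathcal D[X_{r-1}]\le K_{r-1}(n-1,\theta)$, we obtain

$$
K_r(n,\theta)\le\kappa\,K_{r-1}(n-1,\theta)+CJ_{n-1}(\theta)+CN^{-2}.\tag{7}
$$

**Correlations along the decimation.** We bound $J_n$ by the pinning argument of [22]. Let $e_j$ be the conditional entropy of a uniformly chosen spin when $j$ uniformly chosen distinct spins are revealed. This sequence is nonincreasing, with $e_0\le\log2$ and $e_j=0$ for $j\ge n$.

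Given that $j$ spins are revealed, the $i$-th term of $J_n$ is at most $e_j-e_{j+i-1}$. When $\theta$ is uniform on $[0,1]$, the number $j$ is uniform on $\{0,\dots,n\}$. The sum over $j$ telescopes, giving

$$
\int_0^1J_n(\theta)\,\mathrm d\theta\le\frac{\log2}{n+1}\,\mathbb E\binom k2\le\frac{d^2}{n+1}.
$$

Integrate (7) over $\theta$ and iterate it, starting from $K_0\le\log2$. The choice $r=\lceil\log N/\log(1/\kappa)\rceil$ proves the error bound. Only $O(\log N)$ vertices are deleted along the way, so Lemma 5 applies at each level.

**Running time.** Count calls as if no revealed vertex or rejection ever stopped the recursion. A cavity step at $v$ then makes $(p+1)\deg(v)$ cavity calls, at uniform vertices of $H-v$. The degree of $v$ is independent of $H-v$, so the expected number of calls is at most $\sum_{j\le r}(d(p+1))^j=N^{O(1)}$. Each reference computation takes polynomial time. ∎

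### 3.3 Decimation and the proof of Theorem 1

**The proposal.** Give the vertices independent uniform times $\theta_v\in[0,1]$, and assign their spins in order of time. A vertex with $\theta_v<\theta_0$ receives a uniform spin; we set $x_v=0$ for it. Any other vertex receives a spin of mean $x_v=X_r(H,v)$, where $H$ is $G$ with the earlier spins declared revealed.

Let $\xi$ collect the times and the coins of the calls to $X_r$. Given $\xi$, a configuration $\sigma$ is produced with probability

$$
Q_\xi(\sigma)=\prod_v\frac{1+\sigma_vx_v}2>0 .
$$

The algorithm knows this number, and hence the weight

$$
Z\varrho=\frac{\prod_e(1+t_e\sigma_i\sigma_j)}{Q_\xi(\sigma)},\qquad\text{where }\varrho=\frac{\mu(\sigma)}{Q_\xi(\sigma)} .
$$

We first bound $\varrho$ under the target law, that is, with $\sigma=\sigma^*$ and $\xi$ independent of it. Let $m_v$ be the exact conditional mean of $\sigma_v^*$ given $G$ and the earlier spins. Then

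$$
\log\varrho=\sum_v\log\frac{1+\sigma_v^*m_v}{1+\sigma_v^*x_v}.
$$

Each vertex with $\theta_v<\theta_0$ contributes at most $\log2$. By Chebyshev's inequality there are at most $2A_0\log N$ of them, except with probability $O(1/\log N)$.

Call $\Sigma$ the sum of the remaining terms. Given $\theta_v=\theta$, every other vertex precedes $v$ independently with probability $\theta$. Theorem 6 therefore gives

$$
\mathbb E\Sigma=N\int_{\theta_0}^1K_r(N,\theta)\,\mathrm d\theta\le C .
$$

Successive conditioning gives $\mathbb Ee^{-\Sigma}\le1$, so the positive part of $\Sigma$ has mean at most $C+1$.

Put $A=2A_0+1$, and let $\delta(G)$ be the target probability, given $G$, that $\varrho>N^A$. Markov's inequality now yields

$$
\mathbb E\,\delta(G)\le\frac C{\log N}.\tag{8}
$$

**Reweighting.** We finish with a standard importance sampling argument; see [23]. Run $R=\lceil N^{A+2}\rceil$ independent proposals. Let $\hat Z$ be the average of their weights, and select $\hat\sigma$ among them with probability proportional to the weight.

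For a set $\mathcal A$ of configurations, put

$$
U(\mathcal A)=\frac1R\sum_{j=1}^R\varrho_j\,\mathbf 1\{\sigma^j\in\mathcal A\}.
$$

Split each $\varrho_j$ according to whether it exceeds $N^A$. The lower part has second moment at most $N^A$, and the upper part has mean $\delta(G)$. Hence

$$
\mathbb E\big[\,|U(\mathcal A)-\mu(\mathcal A)|\ \big|\ G\big]\le\frac1N+2\delta(G).
$$

For the full set of configurations, $U=\hat Z/Z$. Given the proposals, $\hat\sigma$ lies in $\mathcal A$ with probability $U(\mathcal A)/U$, and

$$
\Big|\frac{U(\mathcal A)}U-\mu(\mathcal A)\Big|\le|U(\mathcal A)-\mu(\mathcal A)|+|U-1| .
$$

The total variation error given $G$ is thus at most $2/N+4\delta(G)$. Together with (8), this proves both bounds of Theorem 1.

The expected running time is polynomial, by Theorem 6. Stopping the algorithm after $N$ times this bound makes it polynomial in the worst case, and adds at most $1/N$ to each error. ∎

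## 4. Conclusions

On the Nishimori line, the replica symmetric cavity equation yields a sampler and a partition function estimate on both sides of the reconstruction threshold. The proof combines three facts: errors on different messages interfere with a favorable sign, a single wrong message is strictly contracted, and the correlations neglected by the equation have bounded total cost along the decimation.

The result has limits. The point $\lambda=1$ is excluded, the exponent of the running time depends on the model, and the proved error decays only as $1/\log N$. Our recursion deletes vertices and tests its answers, so we make no claim about plain BP-guided decimation. The order overcome here is ferromagnetic in the hidden gauge, and nothing follows for the clustered phase of constraint satisfaction problems. Finally, Lemma 2(a) uses the symmetry of $\pi$. The ordinary stochastic block model lacks this symmetry, and is the natural next case.

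## References

1. A. Braunstein, G. Semerjian, *The cavity method: from exact solutions to algorithms* (2022).
2. A. Montanari, F. Ricci-Tersenghi, G. Semerjian, arXiv:0709.1667; F. Ricci-Tersenghi, G. Semerjian, arXiv:0904.3395.
3. A. Coja-Oghlan, *On belief propagation guided decimation for random k-SAT*, arXiv:1007.1328.
4. A. Chatterjee, A. Coja-Oghlan, M. Kang, L. Krieg, M. Rolvien, G. Sorkin, *Belief Propagation guided decimation on random k-XORSAT*, arXiv:2501.17657.
5. K. Liu, S. Mohanty, A. Rajaraman, D. Wu, *Fast mixing in sparse random Ising models*, arXiv:2405.06616.
6. C. Efthymiou, K. Zampetakis, *On sampling diluted spin-glasses with unbounded interactions*, arXiv:2603.22432.
7. A. Galanis, X. Zhang, *Sampling colourings of G(n,d/n) down to non-reconstruction*, arXiv:2611.40185.
8. *Sampling solutions of random k-SAT up to the reconstruction threshold*, arXiv:2612.35227.
9. *Single-site Glauber dynamics samples solutions of random k-SAT up to reconstruction*, arXiv:2612.37672.
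10. *Simulated annealing and non-reconstruction for general spin systems on random regular graphs*, arXiv:2612.35408.
11. *Sampling from the antiferromagnetic Potts model via masked diffusions and belief propagation*, arXiv:2612.45123.
12. K. He, Z. Li, K. Yang, *Condensation and counting in random k-SAT*, arXiv:2612.43793.
13. Zhangsong Li, *Sampling in the replica symmetric regime: from Z₂ synchronization to Sherrington–Kirkpatrick model*, arXiv:2610.08199.
14. F. Guerra, F. Toninelli, *The high temperature region of the Viana–Bray diluted spin glass model*, J. Stat. Phys. 115 (2004).
15. E. Mossel, J. Neeman, A. Sly, *Belief propagation, robust reconstruction and optimal recovery of block models*, arXiv:1309.1380.
16. E. Abbe, E. Cornacchia, Y. Gu, Y. Polyanskiy, *Stochastic block model entropy and broadcasting on trees with survey*, arXiv:2101.12601.
17. Q. Yu, Y. Polyanskiy, *Ising model on locally tree-like graphs: uniqueness of solutions to cavity equations*, IEEE Trans. Inf. Theory 70 (2024).
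18. W. Evans, C. Kenyon, Y. Peres, L. Schulman, *Broadcasting on trees and the Ising model*, Ann. Appl. Probab. 10 (2000).
19. L. Stephan, L. Massoulié, *Non-backtracking spectra of weighted inhomogeneous random graphs*, arXiv:2004.07408.
20. E. Mossel, K. Oleszkiewicz, A. Sen, *On reverse hypercontractivity*, Geom. Funct. Anal. 23 (2013).
21. D. Weitz, *Counting independent sets up to the tree threshold*, STOC 2006.
22. A. Montanari, *Estimating random variables from random sparse observations*, Eur. Trans. Telecommun. 19 (2008); P. Raghavendra, N. Tan, *Approximating CSPs with global cardinality constraints using SDP hierarchies*, SODA 2012.
23. S. Chatterjee, P. Diaconis, *The sample size required in importance sampling*, Ann. Appl. Probab. 28 (2018).
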